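\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Sph{\mathbb{S}^{d-1}}
\newcommand\eps{\varepsilon}
\newcommand\ev[2]{\langle#1,#2\rangle}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}

\begin{document}

\title[The Beurling--Malliavin problem in several variables]{The Beurling--Malliavin problem for regular weights in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\omega\geq0$ be a symbol of order one on $\R^d$ with slightly more than two derivatives. We give a necessary and sufficient condition for the existence of a non-zero function $f$, compactly supported in a prescribed open convex set, such that
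\[ |\widehat f(x)|\lesssim e^{-\omega(x)} . \]
The logarithmic integrals of $\omega$ along lines must be dominated by the increments of the support functions of a growing family of convex sets. For $d\geq2$ this criterion lies strictly between Cohen's sufficient condition and the classical necessary one. We also show that Cohen's theorem fails for weights with fewer than two derivatives.
\end{abstract}

\maketitle

\section{Introduction}

The Fourier transform
\[ \widehat f(x)=\int_{\R^d}f(p)e^{-i\ev{p}{x}}\,dp \]
of a non-zero function with compact support cannot decay arbitrarily fast. Deciding exactly which rates are possible is one of the classical problems surrounding the uncertainty principle; see \cite{HJ} for its history. We call any Lipschitz function $\omega:\R^d\to[0,\infty)$ a \emph{weight}. An \emph{$\omega$-multiplier} is a non-zero compactly supported $f\in L^2(\R^d)$ with $|\widehat f|\lesssim e^{-\omega}$ on $\R^d$. For $d=1$ the problem was solved by Beurling and Malliavin \cite{BM}: if
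\[ \int_\R\frac{\omega(t)}{1+t^2}\,dt<\infty , \]
then there are $\omega$-multipliers with arbitrarily small support, and otherwise there are none.

The search for a counterpart in several variables goes back to H\"ormander (see \cite{Va}). The answer is known for subadditive weights \cite{Bj} and for radial weights \cite{Va}, and Wei \cite{We} has recently characterized the existence of radial multipliers. Weights that depend strongly on the direction have become important through the fractal uncertainty principle \cite{BD,HS,Co}. To describe what is known about them, set
\begin{equation}\label{eq:I}
I_{r,R}(u)=\frac1\pi\int_{r<|t|<R}\frac{\omega(tu)}{t^2}\,dt,\qquad u\in\Sph,\quad 0<r\leq R\leq\infty .
\end{equation}
Restricting $\widehat f$ to lines shows that an $\omega$-multiplier can exist only if
\begin{equation}\label{eq:lines}
\sup_{u\in\Sph}\ \sum_{j\geq0}I_{2^j,2^{j+1}}(u)<\infty .
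\end{equation}
In the other direction, Cohen \cite[Theorem 1.4]{Co} proved a quantitative form of the following result. We write his growth hypothesis in an equivalent dyadic way.

\begin{theorem}[Cohen]\label{t:Cohen}
Let $\omega$ be a weight with $|\partial^\alpha\omega(x)|\lesssim(1+|x|)^{1-|\alpha|}$ for $|\alpha|\leq3$. If
\begin{equation}\label{eq:Cohen}
\sum_{j\geq0}\ \sup_{u\in\Sph}I_{2^j,2^{j+1}}(u)<\infty ,
\end{equation}
then an $\omega$-multiplier exists.
\end{theorem}

The purpose of this article is to close the gap between \eqref{eq:lines} and \eqref{eq:Cohen}. We do so for a class of weights containing Cohen's, and we also determine where the multipliers can be supported. For non-integer $s>1$, we say that a weight is \emph{of class $s$} if the functions $R^{-1}\omega(R\,\cdot)$, $R\geq1$, are bounded in the H\"older space $C^s$ of the annulus $\{\frac12\leq|x|\leq8\}$. It is \emph{regular} if it is of class $s$ for some $s\in(2,3)$.

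The answer involves convexity. Write $h_K(y)=\max_{p\in K}\ev{p}{y}$ for the support function of a non-empty compact convex set $K$. An \emph{$\omega$-chain in $K$} is a family $(K_r)_{r\geq r_*}$ of non-empty compact convex subsets of $K$, for some $r_*>0$, such that
\begin{equation}\label{eq:chain}
h_{K_R}(u)-h_{K_r}(u)\geq I_{r,R}(u),\qquad u\in\Sph,\quad R\geq r\geq r_* .
\end{equation}
Whether a chain exists can be decided by an explicit recursion, in which each step takes a Wulff shape. Put $T_j\emptyset=\emptyset$ and
\[ T_jK=\{p\in\R^d\mid \ev{p}{u}\leq h_K(u)-I_{2^j,2^{j+1}}(u)\text{ for all }u\in\Sph\} . \]

\begin{theorem}\label{t:main}
Let $\omega$ be a regular weight and let $G\subseteq\R^d$ be non-empty, open, and convex. The following are equivalent:
\begin{itemize}
\item[$(i)$] There is an $\omega$-multiplier with support in $G$.
\item[$(ii)$] There is an $\omega$-chain in some compact convex subset of $G$.
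\item[$(iii)$] For some compact convex $K\subset G$ and some $j_0\geq 0$,
\[ T_{j_0}T_{j_0+1}\cdots T_JK\neq\emptyset\qquad\text{for all }J\geq j_0 . \]
\end{itemize}
The multiplier in $(i)$ may be chosen smooth.
\end{theorem}

If \eqref{eq:Cohen} holds, then $(iii)$ holds for every ball $K$ of positive radius. Indeed, $T_j$ is monotone and sends a ball to a set containing the concentric ball whose radius is smaller by $\sup I_{2^j,2^{j+1}}$. We thus recover Theorem \ref{t:Cohen}, with fewer derivatives and arbitrarily small supports. In the plane, the all-or-nothing character of the one-dimensional theorem persists for every regular weight.

\begin{corollary}\label{c:plane}
Let $\omega$ be a regular weight on $\R^2$. If an $\omega$-multiplier exists, then every disc contains the support of one.
\end{corollary}

Our second theorem shows that neither \eqref{eq:lines} nor \eqref{eq:Cohen} is the right condition. It also shows that two is the critical number of derivatives in Theorems \ref{t:Cohen} and \ref{t:main}.

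\begin{theorem}\label{t:examples}
Let $d\geq2$.
\begin{itemize}
\item[$(i)$] There is a weight of class $s$ for all $s$ that violates \eqref{eq:Cohen} and has multipliers with arbitrarily small support.
\item[$(ii)$] There is a weight of class $s$ for all $s$ that has no multiplier, although $\sup_uI_{r,\infty}(u)\to0$ as $r\to\infty$.
\item[$(iii)$] For each $s\in(1,2)$ there is a weight of class $s$ that satisfies \eqref{eq:Cohen} and has no multiplier.
\end{itemize}
\end{theorem}

In particular, the Lipschitz hypothesis of Beurling and Malliavin is not enough in several variables, even under \eqref{eq:Cohen}. We do not characterize the merely Lipschitz weights that have multipliers, and we do not know whether Corollary \ref{c:plane} holds for $d\geq3$.

We now comment on the method. In their work on Hardy's uncertainty principle, Neyt, Toft, and Vindas \cite{NTV} restrict an entire function to the complex lines with real directions, apply a weighted Phragm\'en--Lindel\"of principle on each line, and then recombine the directional bounds into one bound on $\C^d$ \cite[Proposition 1.4]{NTV}. Our argument has a similar outline. Their recombination passes through Taylor coefficients and loses a constant factor, which we cannot afford, since we must recombine at infinitely many scales. We use instead Gaussian damping and the three lines theorem, a device familiar from local versions of Bochner's tube theorem. The loss is then small and additive, and the directional bounds assemble into support functions. Here $B_\rho$ is the closed ball of radius $\rho$ about the origin of $\R^d$.

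\begin{proposition}\label{p:key}
Let $\omega$ be a weight having a multiplier supported in the compact convex set $K$. Let $r_1<r_2<\cdots$ be powers of two such that
\begin{equation}\label{eq:delta}
\delta_n:=(r_n/r_{n+1})^{1/4}
\end{equation}
tends to zero. For all large $n$ there are non-empty compact convex sets $L_n\subseteq K+B_{2\delta_n}$ such that
\[ h_{L_m}(u)-h_{L_n}(u)\geq I_{r_{n+1},r_m}(u)-C_*(\delta_n+\delta_m),\qquad u\in\Sph,\quad m>n, \]
where $C_*$ depends only on $\omega$ and $K$.
\end{proposition}

For the converse we rely on two tools from \cite{Co}: the Poisson extension of a weight along complex lines, and the passage from plurisubharmonic functions to multipliers by H\"ormander's $L^2$ estimates. Cohen modifies the weight so that its extension can be used globally. We use the extension only on three blocks of scales at a time, and the chain allows us to glue the resulting functions.

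The paper is arranged as follows. Section \ref{s:weights} divides the scales into blocks adapted to a weight and collects estimates for Poisson integrals. Section \ref{s:main} contains the proofs of Proposition \ref{p:key}, Theorem \ref{t:main}, and Corollary \ref{c:plane}. The examples of Theorem \ref{t:examples} are constructed in Section \ref{s:examples}.

\section{Weights and their associated scales}\label{s:weights}

We write $z=x+iy\in\C^d$ and $\ev{z}{z}=\sum z_j^2$, so that $\re\ev{z}{z}=|x|^2-|y|^2$. The functions \eqref{eq:I} are extended to $\R^d$ by positive homogeneity of degree one. Recall that the support functions of non-empty compact convex sets are exactly the finite, convex, positively homogeneous functions.

\begin{lemma}\label{l:normal}
If some $\omega$-multiplier is supported in the compact convex set $K$, then there is one, $f$, for which $U=\log|\widehat f|$ satisfies
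\begin{equation}\label{eq:U}
U(0)>-\infty,\qquad U(z)\leq h_K(y)\ \text{ on }\C^d,\qquad U\leq-\omega\ \text{ on }\R^d .
\end{equation}
Moreover, \eqref{eq:lines} holds.
\end{lemma}

\begin{proof}
Since $\omega$ is Lipschitz, we may translate $\widehat f$ by a real vector and assume $\widehat f(0)\neq0$. Multiplication by a small constant then gives \eqref{eq:U}. Choose $\tau>0$ and $C$ with $U(z)\geq-C$ for $|z|\leq\tau$. For $u\in\Sph$, the function $U(\zeta u)-h_K(u)\im\zeta$ is subharmonic and non-positive in the upper half-plane, so it is majorized by the Poisson integral of its boundary values. At $\zeta=i\tau$ this yields
\[ \frac1\pi\int_\R\frac{\tau\,\omega(tu)}{t^2+\tau^2}\,dt\leq C+\tau h_K(u) . \qedhere \]
\end{proof}

\subsection{Separation of scales}

For a regular weight and powers of two $1\leq r<R$, put
\[ a_j=\frac1{j+1}+\|2^{-j}\omega(2^j\,\cdot)\|_{C^2(\{1\leq|x|\leq4\})},\qquad a_{r,R}=\sum_{r\leq2^j<R}a_j . \]
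The next lemma produces long blocks of scales on which $\omega$ is small in $C^2$. It is the only place where more than two derivatives are used.

\begin{lemma}\label{l:blocks}
Let $\omega$ be a regular weight satisfying \eqref{eq:lines}. Then $a_j\to0$. For each $\eps>0$ there are powers of two $r_1<r_2<\cdots$ such that, with $\delta_n$ as in \eqref{eq:delta},
\begin{equation}\label{eq:blocks}
a_{r_n,r_{n+1}}\leq\eps\quad\text{for all }n,\qquad\sum_n\delta_n\leq\eps .
\end{equation}
\end{lemma}

\begin{proof}
Let $\omega$ be of class $s\in(2,3)$, and let $b_j$ be the integral of $2^{-j}\omega(2^j\,\cdot)$ over $\{\frac12\leq|x|\leq8\}$. By \eqref{eq:lines} and polar coordinates, $\sum b_j<\infty$. Comparing $2^{-j}\omega(2^j\,\cdot)$ with its mollification at scale $\tau\leq\frac12$, we get
\[ a_j-\tfrac1{j+1}\lesssim\tau^{s-2}+\tau^{-d-2}b_j . \]
For large $j$ take $\tau=b_j^{1/(s+d)}$, or let $\tau\to0$ if $b_j=0$. It follows that $\sum a_j^\kappa<\infty$ for $\kappa=(s+d)/(s-2)$. In particular $a_j\to0$, while $\sum a_j=\infty$.

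We can therefore divide the large integers into consecutive intervals $[j_n,j_{n+1})$, on each of which the sum of the $a_j$ lies between $\eps/2$ and $\eps$. With $\ell_n=j_{n+1}-j_n$, H\"older's inequality gives
\[ (\eps/2)^\kappa\,\ell_n^{1-\kappa}\leq\sum_{j_n\leq j<j_{n+1}}a_j^\kappa . \]
Hence $\sum\ell_n^{1-\kappa}<\infty$, and so $\sum2^{-\ell_n/4}<\infty$. Take $r_n=2^{j_n}$ and discard finitely many terms.
\end{proof}

Note that \eqref{eq:blocks} is preserved if further initial terms are discarded.

\subsection{Poisson integrals on complex lines}

Following \cite{Co}, we extend $\psi\in C_c(\R^d)$ to the continuous function
\[ E\psi(z)=\frac1\pi\int_\R\frac{\psi(x+ty)}{1+t^2}\,dt,\qquad z\in\C^d . \]
For $u\in\Sph$, the function $\zeta\mapsto E\psi(x+\zeta u)$ is harmonic in the upper half-plane, being the Poisson integral of $t\mapsto\psi(x+tu)$.

Fix a smooth non-decreasing $\chi$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. For powers of two $1\leq r<R$, let
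\[ \omega_{r,R}(x)=\omega(x)\bigl[\chi(|x|/r)-\chi(|x|/R)\bigr],\qquad P_{r,R}=E\omega_{r,R} . \]
The function $\omega_{r,R}$ is supported in $\{r\leq|x|\leq2R\}$, equals $\omega$ on $\{2r\leq|x|\leq R\}$, and satisfies $0\leq\omega_{r,R}\leq\omega$. We also set
\begin{equation}\label{eq:J}
J_{r,R}(y)=\frac1\pi\int_\R\frac{\omega_{r,R}(ty)}{t^2}\,dt=\int_1^2I_{tr,tR}(y)\chi'(t)\,dt\geq I_{2r,R}(y) .
\end{equation}
These quantities are additive over adjacent intervals $[r,R]$. To estimate them we use the rescaled pieces $\psi_j=2^{-j}\omega_{2^j,2^{j+1}}(2^j\,\cdot)$. They are supported in $\{1\leq|x|\leq4\}$, and $P_{2^j,2^{j+1}}(z)=2^jE\psi_j(2^{-j}z)$.

\begin{lemma}\label{l:inner}
For every weight there is $C_1\geq1$ such that, for all powers of two $1\leq r<R$, we have $\omega\leq C_1r$ on $B_{2r}$ and
\[ 0\leq P_{r,R}(z)\leq C_1R,\qquad|P_{r,R}(z)-J_{r,R}(y)|\leq C_1\frac{|z|^2}{r},\qquad z\in\C^d . \]
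\end{lemma}

\begin{proof}
Only the last inequality needs proof. The $\psi_j$ are uniformly bounded and uniformly Lipschitz. We claim that $|E\psi_j(z)-J_{2^j,2^{j+1}}(y)|\lesssim|z|^2$ uniformly in $j$. For $|z|\geq\frac12$ both terms are $O(|z|)$. For $|z|\leq\frac12$ and $y=0$ both vanish. For $|z|\leq\frac12$ and $y=|y|u\neq0$ the difference is
\[ \frac{|y|}\pi\int_{\frac12\leq|t|\leq5}\Bigl(\frac{\psi_j(x+tu)}{t^2+|y|^2}-\frac{\psi_j(tu)}{t^2}\Bigr)dt=O\bigl(|y|(|x|+|y|^2)\bigr) . \]
After rescaling, the $j$th piece contributes $O(2^{-j}|z|^2)$, and we sum over $j$.
\end{proof}

The computation of the Levi form in the next proof is due to Cohen \cite{Co}.

\begin{lemma}\label{l:Levi}
There is $C_0$, depending only on $d$ and $\chi$, such that for every regular weight and all powers of two $1\leq r<R$:
\begin{itemize}
\item[$(i)$] $|P_{r,R}(z)-\omega_{r,R}(x)|\leq C_0a_{r,R}|y|$ on $\C^d$;
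\item[$(ii)$] $C_0a_{r,R}|y|-P_{r,R}(z)$ is plurisubharmonic on $\C^d$;
\item[$(iii)$] $C_0a_{r,R}|y|+I_{r,t}(y)$ is convex on $\R^d$ for each $t\in[r,R]$.
\end{itemize}
\end{lemma}

\begin{proof}
By additivity we may assume $r=2^j$ and $R=2^{j+1}$. By scaling it suffices to prove $(i)$ and $(ii)$ for $\psi=\psi_j$, whose $C^2$ norm is $O(a_j)$. For $y=|y|u\neq0$,
\[ |E\psi(z)-\psi(x)|\leq\frac{|y|}\pi\int_0^\infty\frac{|\psi(x+tu)+\psi(x-tu)-2\psi(x)|}{t^2}\,dt\leq C'a_j|y| , \]
because the numerator is $O(a_j\min\{t^2,1\})$. This is $(i)$.

Let $W=C_0a_j|y|-E\psi$, with $C_0\geq2C'$ large. Since $x+ty=\re((1-it)z)$, the Levi matrix of $E\psi$ at a point with $y\neq0$ is the real symmetric matrix
\[ \frac1{4\pi}\int_\R\nabla^2\psi(x+ty)\,dt . \]
It annihilates $y$ and has norm $O(a_j/|y|)$. The Levi matrix of $|y|$ is $(4|y|)^{-1}$ times the projection onto $y^\perp$. So $W$ is plurisubharmonic off $\R^d$. Furthermore, $W(z)\geq C'a_j|y|-\psi(x)$, with equality on $\R^d$. Hence, for real $x$ and $w\in\C^d\setminus\{0\}$, the mean of $W$ over the circle $\theta\mapsto x+\rho e^{i\theta}w$ is at least $W(x)+c\rho-O(\rho^2)$ with $c>0$. The continuous function $W$ thus has the local sub-mean value property on every complex line, which proves $(ii)$.

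For $2^j\leq|\tau|\leq2^{j+1}$, the Hessian of $y\mapsto|y|\,\omega(\tau y/|y|)/|\tau|$ has norm $O(a_j/|y|)$, and it annihilates $y$ by homogeneity. Integration against $d\tau/|\tau|$ gives the same for $I_{r,t}$. So the function in $(iii)$ has non-negative Hessian off the origin, and for $d\geq2$ it is convex by continuity. For $d=1$ it is a positive multiple of $|y|$.
\end{proof}

\section{Multipliers for regular weights}\label{s:main}

We deduce Theorem \ref{t:main} from two more precise statements. In both, $\omega$ is a regular weight and $K$ is compact and convex.

\begin{proposition}\label{p:nec}
If some $\omega$-multiplier is supported in $K$, then there is an $\omega$-chain in $K+B_\eta$ for every $\eta>0$.
\end{proposition}

\begin{proposition}\label{p:suff}
If there is an $\omega$-chain in $K$, then there is a smooth $\omega$-multiplier supported in $K+B_\eta$ for every $\eta>0$.
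\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:main}]
The two propositions give $(i)\Leftrightarrow(ii)$ and the assertion on smoothness.

If $(K_r)$ is a chain in $K$, then $T_jK_{2^{j+1}}\supseteq K_{2^j}$ for $2^j\geq r_*$. The $T_j$ are monotone, so $T_{j_0}\cdots T_JK\supseteq K_{2^{j_0}}$ when $2^{j_0}\geq r_*$. Thus $(ii)\Rightarrow(iii)$.

Assume $(iii)$. For $j\geq j_0$, the non-empty compact convex sets $T_j\cdots T_JK$ decrease with $J$, because $T_{J+1}K\subseteq K$. Their support functions decrease to that of their intersection $A_j\neq\emptyset$, and so
\[ h_{A_j}+I_{2^j,2^{j+1}}\leq h_{A_{j+1}}\leq h_K . \]
This implies \eqref{eq:lines}, whence $a_j\to0$. Let $\eta>0$. For large $j$ and $2^j\leq r<2^{j+1}$, Lemma \ref{l:Levi}$(iii)$ shows that $h_{A_j}(y)+\eta|y|+I_{2^j,r}(y)$ is a support function. These functions define a chain in $K+B_\eta$, which gives $(ii)$.
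\end{proof}

It remains to prove the propositions and Corollary \ref{c:plane}.

\subsection{Proofs of Propositions \ref{p:key} and \ref{p:nec}}

\begin{proof}[Proof of Proposition \ref{p:key}]
Let $f$ and $U$ be as in Lemma \ref{l:normal}, and let $K\subseteq B_\sigma$. Insert three points between $r_n$ and $r_{n+1}$ so that
\[ r_n<\alpha_n<\rho_n<\beta_n<r_{n+1} \]
is a geometric progression. Its ratio is $1/\delta_n$. Throughout, $n$ is large.

\emph{Step 1: the sets $L_n$.} Define
\[ V_n(y)=\alpha_n+\sup_{x\in\R^d}\Bigl[U(z)-\frac{\re\ev{z}{z}}{\beta_n}\Bigr],\qquad y\in\R^d . \]
This function is finite, and $V_n(y)\leq\alpha_n+h_K(y)+|y|^2/\beta_n$. It is convex: apply the three lines theorem to $\widehat f(z)e^{-\ev{z}{z}/\beta_n}$ on the strips $z=x+iy_0+\zeta(y_1-y_0)$, $0\leq\im\zeta\leq1$, on which that function is bounded. Since $V_n(0)\geq\alpha_n+U(0)\geq\alpha_n/2$, a subgradient $p_n$ of $V_n$ at the origin satisfies
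\begin{equation}\label{eq:Vlower}
V_n(y)\geq\alpha_n/2+\ev{p_n}{y} .
\end{equation}
Put $H_n(y)=\inf_{t>0}V_n(ty)/t$. By \eqref{eq:Vlower} and the choice $t=\rho_n/|y|$,
\[ \ev{p_n}{y}\leq H_n(y)\leq h_K(y)+2\delta_n|y| . \]
In particular $|p_n|\leq\sigma+2$. The function $H_n$ is positively homogeneous, and it is convex because $\tau V_n(y/\tau)$ is jointly convex in $y$ and $\tau>0$. Hence $H_n=h_{L_n}$ for a non-empty compact convex set $L_n\subseteq K+B_{2\delta_n}$.

\emph{Step 2: the Phragm\'en--Lindel\"of principle on complex lines.} Fix $m>n$ and $u\in\Sph$. Choose $t>0$ with $V_m(tu)\leq t(H_m(u)+\delta_m)$. By \eqref{eq:Vlower},
\[ t\geq\frac{\alpha_m}{4\sigma+10}=\frac{r_m}{(4\sigma+10)\delta_m}\geq\rho_n . \]
Let $P=P_{r_{n+1}/2,\,r_m}$ and $C_2=1+(4\sigma+10)C_1$. Lemma \ref{l:inner} gives $P\leq C_1r_m\leq(C_2-1)\delta_mt$. For fixed $x\in\R^d$, consider
\[ v(\zeta)=U(x+\zeta u)-\frac{\re\ev{x+\zeta u}{x+\zeta u}}{\beta_m}+P(x+\zeta u)-(H_m(u)+C_2\delta_m)\im\zeta . \]
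On the strip $0\leq\im\zeta\leq t$, this function is upper semicontinuous and bounded above, and it is subharmonic in the interior. On the lower edge $v\leq0$, since $U+P\leq0$ on $\R^d$. On the upper edge,
\[ v\leq V_m(tu)+(C_2-1)\delta_mt-(H_m(u)+C_2\delta_m)t\leq0 . \]
Therefore $v(i\rho_n)\leq0$. We bound $P$ from below by Lemma \ref{l:inner} and \eqref{eq:J}, and use $\beta_m\geq r_{n+1}$, to obtain
\[ U(x+i\rho_nu)\leq\rho_n\bigl(H_m(u)+C_2\delta_m-I_{r_{n+1},r_m}(u)\bigr)+\frac{(1+2C_1)|x|^2+2C_1\rho_n^2}{r_{n+1}} . \]

\emph{Step 3: recombination.} For large $n$ we have $(1+2C_1)/r_{n+1}\leq1/\beta_n$, so the damping in the definition of $V_n$ absorbs the term containing $|x|^2$. Hence
\[ H_n(u)\leq\frac{V_n(\rho_nu)}{\rho_n}\leq H_m(u)-I_{r_{n+1},r_m}(u)+C_2\delta_m+2\delta_n+2C_1\delta_n^2 . \qedhere \]
\end{proof}

Proposition \ref{p:key} does not see the weight on the blocks used to define $L_n$ and $L_m$. We recover this part by averaging over the choice of those blocks.

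\begin{proof}[Proof of Proposition \ref{p:nec}]
Fix an integer $N\geq2$ and $\eps>0$. By Lemmas \ref{l:normal} and \ref{l:blocks} there is a sequence $(r_n)$ satisfying \eqref{eq:blocks}. After discarding initial terms, the conclusion of Proposition \ref{p:key} holds for all $n\geq1$. Put $e_n=0$ for $n\leq N$ and $e_{n+N}=e_n+C_*(\delta_n+\delta_{n+N})$, so that $e_n\leq2C_*\eps$. For $1\leq k\leq N$, $n\equiv k\pmod N$, and $r_n\leq r<r_{n+N}$, define
\[ h^k_r(y)=h_{L_n}(y)+(C_0N\eps+e_n)|y|+I_{r_{n+1},\max\{r,r_{n+1}\}}(y) . \]
These are support functions, by Lemma \ref{l:Levi}$(iii)$. By Proposition \ref{p:key} with $m=n+N$, the jump of $r\mapsto h_r^k(y)$ at $r_{n+N}$ is non-negative. So $h_r^k$ is non-decreasing in $r$, and
\[ h^k_r(y)\leq h_K(y)+\eps'|y|,\qquad\eps'=(C_0N+2C_*+2)\eps . \]
Moreover, for $R\geq r\geq r_N$, the increment $h_R^k(u)-h_r^k(u)$ is at least the integral \eqref{eq:I} with the sets $\{r_n\leq|t|<r_{n+1}\}$, $n\equiv k\pmod N$, left out. Each $t$ is left out for exactly one $k$. Consequently, the functions $\frac1{N-1}\sum_{k=1}^Nh^k_r$, $r\geq r_N$, define an $\omega$-chain in $\frac N{N-1}(K+B_{\eps'})$. This set lies in $K+B_\eta$ if we choose first $N$ large and then $\eps$ small.
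\end{proof}

\subsection{Proof of Proposition \ref{p:suff}}

We use the following form of the H\"ormander--Bombieri theorem \cite[Theorem 4.4.4]{Ho}. If $U$ is plurisubharmonic on $\C^d$ and $e^{-2U}$ is integrable near the origin, then there is an entire function $F$ with
\begin{equation}\label{eq:Ho}
F(0)=1,\qquad\int_{\C^d}|F(z)|^2e^{-2U(z)}(1+|z|^2)^{-3d}\,dx\,dy<\infty .
\end{equation}

\begin{proof}[Proof of Proposition \ref{p:suff}]
Let $(K_r)_{r\geq r_*}$ be a chain in $K$. Then \eqref{eq:lines} holds. Given $0<\eps\leq1/(C_1+1)$, choose $(r_n)$ as in \eqref{eq:blocks} with $r_1\geq r_*$. The functions
\[ h_n=\int_1^2h_{K_{tr_n}}\chi'(t)\,dt \]
are convex and at most $h_K$. By \eqref{eq:chain} and \eqref{eq:J},
\begin{equation}\label{eq:incr}
h_{n+1}-h_n\geq J_{r_n,r_{n+1}} .
\end{equation}
For $n\geq3$ let $\lambda_n=(C_1+1)(\delta_{n-1}+\delta_n)\leq1$ and $\mu_n=2\sum_{3\leq k<n}\lambda_k$, and define
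\begin{align*}
U_n(z)={}&h_{n+1}(y)+3C_0\eps|y|-P_{r_{n-2},r_{n+1}}(z)-C_1r_{n-2}\\
&+\mu_n|y|-\frac{\lambda_n}{r_n}\re\ev{z}{z} .
\end{align*}
Each $U_n$ is continuous and plurisubharmonic, by Lemma \ref{l:Levi}$(ii)$.

We first bound $U_n$ from above. For $|x|\leq r_n$ we have $\omega(x)\leq\omega_{r_{n-2},r_{n+1}}(x)+C_1r_{n-2}$. Also $\mu_n+\lambda_n\leq4(C_1+1)\eps$. With $C_3=6C_0+4(C_1+1)$, Lemma \ref{l:Levi}$(i)$ therefore gives
\begin{equation}\label{eq:upper}
U_n(z)\leq\Phi(z):=h_K(y)+C_3\eps|y|-\omega(x),\qquad|z|\leq r_n .
\end{equation}

Next we show that
\begin{equation}\label{eq:match}
U_n(z)\leq U_{n+1}(z),\qquad|z|=r_n .
\end{equation}
On this sphere, \eqref{eq:incr} and Lemma \ref{l:inner} yield
\[ h_{n+2}(y)-h_{n+1}(y)-P_{r_{n+1},r_{n+2}}(z)\geq-C_1r_n^2/r_{n+1}\geq-C_1\delta_nr_n . \]
We also have $P_{r_{n-2},r_{n-1}}\geq0$, $r_{n-1}\leq\delta_{n-1}r_n$, and $r_n^2-2r_n|y|\leq\re\ev{z}{z}\leq r_n^2$. Hence
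\[ U_{n+1}(z)-U_n(z)\geq-C_1(\delta_n+\delta_{n-1})r_n+2\lambda_n|y|+\lambda_n(r_n-2|y|)-\delta_nr_n\geq0 . \]

For $N\geq3$ and $|z|<r_N$, put
\[ U^N(z)=\max\{U_n(z)\mid3\leq n\leq N,\ |z|\leq r_n\} . \]
By \eqref{eq:match}, $U^N$ is continuous. It is plurisubharmonic off the spheres $|z|=r_n$. Near such a sphere it majorizes the plurisubharmonic function $\max_{n<m\leq N}U_m$, and it equals that function on the sphere. So $U^N$ is plurisubharmonic on $|z|<r_N$. The $U^N$ increase with $N$ and are bounded by $\Phi$, by \eqref{eq:upper}. The upper semicontinuous regularization $U$ of their limit is thus plurisubharmonic on $\C^d$. It satisfies $U\leq\Phi$ everywhere and $U\geq U_3$ near the origin.

Take $F$ as in \eqref{eq:Ho}. Since $\Phi$ is Lipschitz, the mean value inequality on unit balls gives
\[ |F(z)|\lesssim(1+|z|)^{3d}\exp\bigl(h_K(y)+C_3\eps|y|-\omega(x)\bigr) . \]
By the Paley--Wiener--Schwartz theorem, $F$ is the Fourier transform of a distribution supported in $K+B_{C_3\eps}$. Its convolution with a test function of integral one supported in $B_\eps$ is a smooth $\omega$-multiplier supported in $K+B_{(C_3+1)\eps}$. As $C_3$ does not depend on $\eps$, the proof is complete.
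\end{proof}

\subsection{Proof of Corollary \ref{c:plane}}

Write $A\ominus M=\{p\mid p+M\subseteq A\}$, and let $|A|$ denote area. We need the following fact, which is special to the plane \cite[Section 3.2]{Sc}. If $A\subset\R^2$ is compact and convex, then every non-empty intersection $L$ of translates of $A$ is a summand of $A$, that is, $A=L+M$ for some compact convex $M$.

\begin{lemma}\label{l:area}
Let $A'\subseteq A$ and $M$ be non-empty compact convex sets. Then
\[ |A\ominus M|-|A'\ominus M|\leq|A|-|A'| . \]
\end{lemma}

\begin{proof}
Suppose first that $A'=A\cap\{p\mid\ev{p}{u}\leq c\}$. Choose $q\in M$ with $\ev{q}{u}=h_M(u)$. Translation by $q$ maps $(A\ominus M)\setminus(A'\ominus M)$ into $A\setminus A'$. A general $A'$ is obtained from $A$ by countably many such cuts, and we add the corresponding inequalities.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:plane}]
By Proposition \ref{p:nec} there is an $\omega$-chain $(K_r)$. Let $D$ be a closed disc of positive radius, and put $A_j=K_{2^j}+D$. These sets increase and are uniformly bounded, so there is $j_0$ with $|A_j|-|A_{j_0}|<|D|$ for all $j\geq j_0$.

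Fix $J\geq j_0$ and set $D_{J+1}=D$. We construct summands $D_j$ of $A_j$, for $j=J,\dots,j_0$, such that $|D|-|D_j|\leq|A_{J+1}|-|A_j|$. Given $A_{j+1}=D_{j+1}+M$, let $D_j=A_j\ominus M$. Since $D_{j+1}=A_{j+1}\ominus M$, the required inequality follows from Lemma \ref{l:area}. In particular $D_j\neq\emptyset$, so $D_j$ is a summand of $A_j$. Moreover,
\[ h_{D_j}\leq h_{A_j}-h_M=h_{D_{j+1}}-(h_{A_{j+1}}-h_{A_j})\leq h_{D_{j+1}}-I_{2^j,2^{j+1}} , \]
that is, $D_j\subseteq T_jD_{j+1}$. Thus $T_{j_0}\cdots T_JD\supseteq D_{j_0}\neq\emptyset$, and Theorem \ref{t:main} applies to any open disc containing $D$.
\end{proof}

\section{Line-wise conditions and weights of low regularity}\label{s:examples}

In this section $d\geq2$. The first two examples rest on the fact that smoothness places no restriction on logarithmic integrals over long ranges of scales.

\begin{lemma}\label{l:realize}
Let $g_1,g_2,\dots$ be smooth, even, non-negative functions on $\Sph$. There are a weight $\omega$, of class $s$ for all $s$, and radii $1=R_1<R_2<\cdots\to\infty$ such that
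\[ I_{R_k,r}(u)=\vartheta_k(r)g_k(u),\qquad u\in\Sph,\quad R_k\leq r\leq R_{k+1}, \]
where $\vartheta_k$ increases from $0$ to $1$. If $\sum_k\sup g_k=\infty$, then $\omega$ violates \eqref{eq:Cohen}.
\end{lemma}

\begin{proof}
Take $0\leq\phi\in C_c^\infty(0,1)$ with integral one. Put $\ell_k=1+\|g_k\|_{C^k}$, $R_{k+1}=e^{\ell_k}R_k$, and
\[ \omega(x)=\frac\pi2|x|\sum_k\frac{g_k(x/|x|)}{\ell_k}\,\phi\Bigl(\frac{\log(|x|/R_k)}{\ell_k}\Bigr) . \]
The terms have disjoint supports, and the functions $g_k/\ell_k$ are bounded in every $C^m$. So $\omega$ is of class $s$ for all $s$. The formula for $I_{R_k,r}$ is immediate. Each dyadic interval meets at most two of the intervals $[R_k,R_{k+1}]$, so the sum in \eqref{eq:Cohen} is at least $\frac12\sum_k\sup g_k$.
\end{proof}

\subsection{Proofs of Theorem \ref{t:examples}$(i)$ and $(ii)$}

In both proofs, the sequence $(g_k)$ consists of consecutive finite stages indexed by $m\geq2$, and $\omega$ is the weight given by Lemma \ref{l:realize}.

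\begin{proof}[Proof of Theorem \ref{t:examples}$(i)$]
Choose a smooth partition of unity $\eta_{m,1},\dots,\eta_{m,m}$ on $\Sph$ consisting of even functions with maximum $1$, and an integer $N_m\geq\sum_l\|\eta_{m,l}\|_{C^2}$. Stage $m$ runs $N_m$ times through the list
\[ m^{-2}N_m^{-1}\eta_{m,l},\qquad l=1,\dots,m . \]
Then $\sum_k\sup g_k=\sum_m1/m=\infty$, so \eqref{eq:Cohen} fails.

Let $r_*$ be the radius at which stage $m_0$ begins. Every complete run through a list adds up to a constant. Hence, for $r\geq r_*$, the restriction of $I_{r_*,r}$ to $\Sph$ is the sum of a constant in $[0,\sum_{m\geq m_0}m^{-2}]$ and a function of $C^2$ norm at most $m_0^{-2}$. Given $\eps>0$, the functions $\eps|y|+I_{r_*,r}(y)$ are therefore convex and at most $2\eps|y|$ once $m_0$ is large. They define an $\omega$-chain in $B_{2\eps}$, and Proposition \ref{p:suff} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:examples}$(ii)$]
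Let $\Gamma$ be the unit circle of $\R^2\times\{0\}$. Inscribe in $\Gamma$ a family of $m^2$ regular $2m$-gons with pairwise disjoint vertex sets. Stage $m$ consists of $m^2$ smooth even functions with disjoint supports and values in $[0,m^{-3/2}]$, each equal to $m^{-3/2}$ at the vertices of one of the polygons. This stage contributes at most $m^{-3/2}$ to $I_{1,\infty}(u)$, so $\sup_uI_{r,\infty}(u)\to0$.

Suppose a multiplier exists. By Proposition \ref{p:nec} there is a chain $(K_r)$ in some ball $B_\sigma$. For large $k$, let $\sigma_k=\max_\Gamma h_{K_{R_k}}\in[0,\sigma]$. This is the largest norm of a point in the projection of $K_{R_k}$ onto the plane of $\Gamma$. If $g_k$ belongs to stage $m$, then some vertex $u$ of its polygon satisfies $h_{K_{R_k}}(u)\geq\sigma_k\cos\frac\pi{2m}$. By \eqref{eq:chain},
\[ \sigma_{k+1}\geq\sigma_k\cos\frac\pi{2m}+m^{-3/2}\geq\sigma_k+m^{-3/2}-2\sigma m^{-2} . \]
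So $\sigma_k$ grows by at least $\sqrt m-2\sigma$ during stage $m$. This is impossible for large $m$.
\end{proof}

\subsection{Proof of Theorem \ref{t:examples}$(iii)$}

We place the weight on thin ridges that are almost radial. Lines through the origin cross the ridges quickly, but nearby lines run along them.

\begin{proof}[Proof of Theorem \ref{t:examples}$(iii)$]
Fix $\gamma$ with $\frac12<\gamma<\frac1s$. For large $k$ put
\[ w_k=k^{-1/s},\qquad\theta_k=2\pi/\lceil k^\gamma\rceil . \]
Then $w_k=o(\theta_k)$ and $\theta_k^2=o(1/(k\log k))$. In the plane $\R^2\times\{0\}$, let $v_l$ be the unit vector with polar angle $l\theta_k$, let $v_l^\perp$ be its rotation by $\pi/2$, and consider the segments
\[ S_l=\{\theta_kv_l^\perp+tv_l\mid1\leq t\leq2\},\qquad1\leq l\leq\lceil k^\gamma\rceil . \]
Choose a smooth $\phi_k:\R^d\to[0,1/k]$ that equals $1/k$ within distance $w_k$ of $\bigcup_lS_l$, vanishes beyond distance $2w_k$, and satisfies $|\partial^\alpha\phi_k|\lesssim k^{-1}w_k^{-|\alpha|}$ for $|\alpha|\leq2$. Since $k^{-1}=w_k^s$, the $\phi_k$ are bounded in $C^s$. Take radii $R_k\geq1$ with $\theta_{k+1}R_{k+1}\geq20R_k$. Then
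\[ \omega(x)=\sum_kR_k\phi_k(x/R_k) \]
is a weight of class $s$.

We first verify \eqref{eq:Cohen}. Fix $u\in\Sph$. If $tu$ is within $2w_k$ of $S_l$, then $|t|\leq3$ and $|t\ev{u}{v_l^\perp}-\theta_k|\leq2w_k$. This confines $t$ to an interval of length $O(w_k/\theta_k)$. Also, $u$ or $-u$ is within $O(\theta_k)$ of $v_l$, which leaves $O(1)$ values of $l$. So the sum in \eqref{eq:Cohen} is at most a constant times
\[ \sum_k\frac{w_k}{k\theta_k}\lesssim\sum_kk^{-1-1/s+\gamma}<\infty . \]

Suppose now that a multiplier exists, and restrict the function $U$ of \eqref{eq:U} to $\C^2\times\{0\}$. From here on all points lie in this subspace. The function
\[ \sigma(r)=\sup\{U(z)/|y|\mid|z|\leq r,\ y\neq0\},\qquad r\geq1, \]
is non-decreasing and bounded. We will show that, for large $k$,
\begin{equation}\label{eq:drop}
\sigma(20R_k)-\sigma(\theta_kR_k)\geq\frac c{k\log k} .
\end{equation}
Summation over $k$ then gives a contradiction.

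Fix a large $k$, drop it from $R_k,w_k,\theta_k$, and put
\[ W(z)=R^{-1}U(Rz)-\sigma(20R)|y| . \]
Then $W\leq0$ for $|z|\leq20$, and $W\leq-\phi_k$ on $\R^2$. For real vectors $x,v$ with $|x|\leq1$ and $|v|\leq\frac32$, the function $\zeta\mapsto W(x+\zeta v)$ is subharmonic and non-positive in the half-disc $\mathcal D=\{|\zeta|<10,\ \im\zeta>0\}$. The constants $c,c_1,c_2>0$ below do not depend on $k$.

Let $|x|\leq\theta$, let $u$ be a unit vector, and let $|\zeta-i|\leq\frac12$. Choose $l$ with $|v_l-u|\leq\theta$, and put $z^*=\theta v_l^\perp+\zeta v_l$, so that $|x+\zeta u-z^*|\leq4\theta$. Any $z'$ with $|z'-z^*|\leq w/6$ can be written as $z'=x'+\zeta v'$ with real $x',v'$ satisfying
\[ |x'-\theta v_l^\perp|\leq w/3,\qquad|v'-v_l|\leq w/3 . \]
Then $W(x'+tv')\leq-1/k$ for $1\leq t\leq2$. The harmonic measure of $[1,2]$ in $\mathcal D$ is bounded below at $\zeta$, so $W(z')\leq-c_1/k$.

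On the ball $|z'-z^*|\leq8\theta$ we have $|\im z'|=\ev{\im z'}{v_l}+O(\theta^2)$. There, $W$ thus differs by $O(\theta^2)$ from a plurisubharmonic function. The maximum of the latter over concentric balls is a convex function of the logarithm of the radius. Comparing the radii $w/6<4\theta<8\theta$, we get
\[ W(x+\zeta u)\leq O(\theta^2)-\frac{c_1\log2}{k\log(48\theta/w)}\leq-\frac{c_2}{k\log k},\qquad|\zeta-i|\leq\tfrac12 . \]
Finally, the Green function of $\mathcal D$ with pole at $i$ is bounded on the circle $|\zeta-i|=\frac12$, and its value at $i\tau$ is at least a constant times $\tau$ for $0<\tau\leq\frac12$. By the maximum principle,
\[ W(x+i\tau u)\leq-\frac{c\,\tau}{k\log k},\qquad0<\tau\leq\tfrac12 . \]
This holds for all $|x|\leq\theta$ and all unit vectors $u$, which proves \eqref{eq:drop}.
\end{proof}

\end{document}
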